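\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bx}{\mathbf{x}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

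\title{Frobenius summands of modular invariant rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ring of invariants of a finite linear group has finite
$F$-representation type whenever the representation is defined over a finite
field. This answers a question of Hashimoto and Singh. For groups without
pseudo-reflections the condition is also necessary. Over any algebraically
closed field of positive characteristic we bound the ranks of the
indecomposable Frobenius summands. We deduce that every local cohomology
module of a modular invariant ring, over any field, has finitely many
associated primes. The proofs use a double complex built on a relatively
projective resolution, in which one of the two differentials can be made zero.
\end{abstract}
\maketitle

\section*{Introduction}

Let $G$ be a finite group acting linearly on a finite dimensional vector space
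$V$ over a perfect field $k$ of characteristic $p>0$. Put $S=k[V]$ and $R=S^G$.
When $p$ divides the order of $G$, the ring $R$ need not be a direct summand of
$S$, and it may fail to be Cohen--Macaulay or $F$-pure. One way to study it is
through the modules $R^{1/q}$, where $q=p^e$. Their indecomposable graded
direct summands are the \emph{Frobenius summands} of $R$. Following Smith and
Van den Bergh \cite{SV}, we say that $R$ has \emph{finite $F$-representation
type} (FFRT) if there are only finitely many of these, up to isomorphism and
shift of degree.

Smith and Van den Bergh proved that invariant rings of linearly reductive
groups have FFRT, which covers finite groups of order prime to $p$. In the
modular case, Hashimoto and Symonds \cite{HSy} determined the asymptotic
behaviour of $R^{1/q}$. This describes the summands that make up a positive
proportion of the rank, but does not control the others. Hashimoto and Singh
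\cite{HS} proved FFRT for monomial representations. They also found a subgroup
of order $9$ of $\GL_3$, over the algebraic closure of $\F_3(t)$, whose
invariant ring does not have FFRT. Their example needs the transcendental $t$,
and they left open whether $R$ always has FFRT when $k=\overline{\F}_p$
\cite[section 1]{HS}.

We show that it does. More precisely, $R$ has FFRT whenever the representation
is defined over a finite field (theorem \ref{thm:ffrt}). If $k$ is
algebraically closed and $G$ contains no pseudo-reflections, this condition is
also necessary (corollary \ref{cor:iff}). These results come from a statement
that holds over every algebraically closed field of characteristic $p$. The
Frobenius summands have bounded rank, and the number of different ones in a
single $R^{1/q}$ is bounded independently of $q$ (theorem \ref{thm:bounded} and
corollary \ref{cor:bounded}).

This boundedness is enough to control local cohomology. The modules $H^i_I(A)$
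are known to have finitely many associated primes when $A$ is regular of
characteristic $p$, by Huneke and Sharp \cite{HuS}, and when $A$ is a direct
summand of such a ring, by N\'u\~nez-Betancourt \cite{NB}. The same holds when
$A$ has FFRT \cite{TT,HNB,DQ}. We prove it for every ring $S^G$ over every
field of characteristic $p$, including the invariant rings that do not have
FFRT (theorem \ref{thm:ass}).

We phrase one step of our proof in terms of a double complex, following
Parker's calculation of higher extensions for
$\mathrm{SL}_2$ \cite{P}. She uses resolutions that are equivariant for the
whole group but are only required to be injective for a subgroup. When one
family of differentials in the resulting double complex vanishes, the spectral
sequence degenerates and gives a recursion. We resolve $S^{1/q}$ by modules
induced from proper subgroups, and take a Koszul complex on transfers in the
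second direction. After a change of basis the Koszul differentials vanish. This
bounds the rank of the part of $S^{1/q}$ that does not come from proper
subgroups by a constant times $q^d$, where $d=\dim V^G$. On the other hand,
translations by $V^G$ force every summand of that part to occur at least a
constant times $q^d$ times. So each summand has bounded rank.

The closest earlier finiteness theorem is that of Karagueuzian and Symonds
\cite{KS}, see also \cite{Sy}. It says that over a finite field $S$ has only
finitely many indecomposable summands as a $kG$-module. Orbit products and
relative projectivity, which we use, are familiar from that work. The extra
difficulty here is to keep the action of $S^q$, uniformly in $q$. We do not use
their theorem, and we recover its finiteness assertion in corollary
\ref{cor:KS}. In the last section we extend theorem \ref{thm:ffrt} to algebraic
groups whose identity component is a torus.

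\section{Notation}

Unless we say otherwise, $k$ is algebraically closed of characteristic $p>0$
and $q=p^e$ with $e\ge0$. The space $V$ has dimension $n\ge1$, and $G$ is a
finite subgroup of $\GL(V)$. We give $S=k[V]$ its standard grading, write $S_+$
for the ideal of the origin, and put $R=S^G$. Constants in estimates $O(-)$ are
independent of $e$. If $\bg=(g_1,\dots,g_c)$ is a list of homogeneous
polynomials of positive degree, then $\delta(\bg)$ is the dimension of their
common zero set.

Let $\cC_G$ be the category of finitely generated $\Q$-graded free $S$-modules
$X$ with a degree preserving action of $G$ such that
$\gamma(sx)=\gamma(s)\gamma(x)$. We write $\Hom(X,X')$ for the graded space of
all $S$-linear $G$-maps. Its degree zero part is finite dimensional, so the
Krull--Schmidt theorem holds for graded direct sums. Two graded modules are
\emph{similar} if they are isomorphic after a shift of degree. For a subgroup
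$H$ we have restriction and induction functors between $\cC_G$ and $\cC_H$. For
$X\in\cC_G$ there is a natural isomorphism
$X\otimes_k k[G/H]\cong\Ind_H^GX$.

We will need multiplicities to be functorial. Let $Y\in\cC_G$ be
indecomposable. Its non-invertible homogeneous endomorphisms span the kernel of
an algebra homomorphism $\epsilon_Y:\End(Y)\to k$. Define
$$
\Phi_Y(X)=\Hom(Y,X)\big/\{\alpha\mid \epsilon_Y(\beta\alpha)=0
\text{ for all }\beta\in\Hom(X,Y)\}.
$$
This is an additive functor to graded vector spaces, and $\dim\Phi_Y(X)$ is the
number of summands similar to $Y$ in a decomposition of $X$. We put
$\Phi^G=\bigoplus_Y\Phi_Y$, taking one $Y$ from each similarity class. A
homogeneous map between indecomposable objects is invertible if and only if its
image under $\Phi^G$ is non-zero.

\begin{lem}\label{lem:ind}
Let $H\le G$, and suppose that the indecomposable summands of $X\in\cC_H$ have
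rank at most $r$. Then the $\End(X)$-module $\Phi^G(\Ind_H^GX)$ has a
filtration with sections of the form $\Phi_Y(X)$, where $Y\in\cC_H$, in which
each $Y$ occurs at most $r|G|$ times.
\end{lem}
\begin{proof}
The map $\End(X)\to\prod_Y\End_k(\Phi_Y(X))$ is onto. Let $J$ be its kernel.
The degree zero part $J_0$ is the radical of the finite dimensional algebra
$\End(X)_0$. It follows that $J$ kills every graded simple module: otherwise
some homogeneous $v\ne0$ would satisfy $v=jv$ with $j\in J_0$ nilpotent. So the
composition factors of $\Phi^G(\Ind_H^GX)$ are among the $\Phi_Y(X)$. The
multiplicity of $\Phi_Y(X)$ is the dimension of the image of an idempotent
projecting $X$ onto one summand similar to $Y$. This dimension is
$\dim\Phi^G(\Ind_H^GY)\le\rank\Ind_H^GY\le r|G|$.
\end{proof}

Put $X_e=S^{1/q}$. This is an object of $\cC_G$ with a basis of monomials whose
degrees lie in $[0,n)$, and $(X_e)^G=R^{1/q}$. Put $D_e=\End_{S^q}(S)$. Taking
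$q$th roots identifies the endomorphism ring of $X_e$ in $\cC_H$ with $D_e^H$.
This ring contains $S^H$, with $a\in S^H$ acting on $X_e$ as multiplication by
$a^{1/q}$. \emph{We always regard $\Phi^H(X_e)$ as an $S^H$-module in this
way.} The scalars are then twisted by an automorphism of $k$, which does not
change dimensions.

Finally, with $H$ running over the proper subgroups of $G$, we have the
transfer ideals
$$
\ft=\sum_{H}\Tr_H^G(S^H)\subseteq R,\qquad
\fT_e=\sum_{H}\Tr_H^G(D_e^H)\subseteq D_e^G .
$$
The second is a two-sided ideal and contains the first.

\section{Double complexes}\label{sect:double}

Let $A$ be a commutative ring and let $K(\bg)$ be the Koszul complex on a list
$\bg=(g_1,\dots,g_c)$ in $A$. It lies in homological degrees $0$ to $c$. We
write $\ell$ for length, and for an $A$-module $M$ we put
$$
h(\bg;M)=\sum_i\ell\bigl(H_i(K(\bg)\otimes M)\bigr).
$$
This is additive on direct sums and subadditive on short exact sequences. The
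usual long exact sequences give
\begin{equation}\label{eq:koszul}
h(\bg,x;M)\le 2h(\bg;M),\qquad h(\bg,xy;M)\le h(\bg,x;M)+h(\bg,y;M).
\end{equation}
Let $\bg^m=(g_1^m,\dots,g_c^m)$. These elements lie in the ideal $(\bg)$, so
$h(\bg,\bg^m;M)=2^ch(\bg;M)$. Hence \eqref{eq:koszul} gives
\begin{equation}\label{eq:power}
h(\bg;M)\le h(\bg^m;M).
\end{equation}

Now let $C=(\cdots\to C_1\to C_0)$ be a complex of $A$-modules of finite
length. The double complex $K_i(\bg)\otimes C_j$ has two spectral sequences,
and they give
\begin{equation}\label{eq:ss}
\ell\bigl(H_l(K(\bg)\otimes C)\bigr)\le\sum_{j=l-c}^{l}h(\bg;C_j),\qquad
\ell\bigl(H_l(K(\bg)\otimes C)\bigr)\le\sum_{j=l-c}^{l}h(\bg;H_j(C)).
\end{equation}
To bound the homology of $C$ itself, we need the second spectral sequence to
degenerate.

\begin{lem}\label{lem:zero}
Let $\bff=(f_1,\dots,f_c)$, and suppose that multiplication by each $f_i$ on
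$C$ is null-homotopic by an $A$-linear homotopy. Then $K(\bff)\otimes C$ is
isomorphic to the complex obtained from it by replacing the Koszul
differentials by zero. In particular
$$
H_l(K(\bff)\otimes C)\cong\bigoplus_{i=0}^cH_{l-i}(C)^{\oplus\binom ci}.
$$
\end{lem}
\begin{proof}
The complex $K(f_1)\otimes C$ has terms $C_l\oplus C_{l-1}$ and differential
$(u,v)\mapsto(du+f_1v,-dv)$. Write $f_1=d\sigma+\sigma d$. The $A$-linear
automorphism $(u,v)\mapsto(u+\sigma v,v)$ transforms this differential into
$(u,v)\mapsto(du,-dv)$. So $K(f_1)\otimes C$ is the direct sum of $C$ and a
shift of $C$. Now tensor with $K(f_2,\dots,f_c)$ and use induction on $c$.
\end{proof}

\begin{cor}\label{cor:bound}
Under the hypothesis of lemma \ref{lem:zero} we have, for all $j\ge0$,
$$
\ell(H_j(C))\le\sum_{i=j}^{j+c}h(\bff;C_i).
$$
\end{cor}
\begin{proof}
The module $H_j(C)$ is a direct summand of $H_{j+c}(K(\bff)\otimes C)$. Apply
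the first inequality of \eqref{eq:ss}.
\end{proof}

\begin{rem}
Lemma \ref{lem:zero} is the standard splitting of the cone of a null-homotopic
map. It puts us in the situation of \cite[lemma 2.1 and corollary 2.3]{P},
where one family of differentials is zero. What we gain is that for $j\ge1$ the
bound in corollary \ref{cor:bound} does not involve $C_0$. In our application
$C_0$ is the only term that is not known by induction.
\end{rem}

The next lemma lets us return to $C_0$ afterwards.

\begin{lem}\label{lem:bottom}
For any complex $C$ as above and any list $\bg$ of length $c$ we have
$$
h(\bg;C_0)\le(c+1)\Bigl(\sum_{j=0}^{c}h(\bg;H_j(C))
+\sum_{j=1}^{c+1}h(\bg;C_j)\Bigr).
$$
\end{lem}
\begin{proof}
The term $C_0$ is a subcomplex of $C$, so for $0\le l\le c$ there is an exact
sequence
$$
H_{l+1}(K(\bg)\otimes C/C_0)\to H_l(K(\bg)\otimes C_0)\to H_l(K(\bg)\otimes C).
$$
Bound the left hand term by the first inequality of \eqref{eq:ss} and the right
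hand term by the second.
\end{proof}

\begin{lem}\label{lem:trunc}
Let $T=k[t_1,\dots,t_d]$ have its standard grading, and let $\bg$ be a list of
homogeneous elements of positive degree with $\dim T/(\bg)=\delta$. As $m$ runs
through the powers of $p$ we have
$h(\bg;T/(t_1^m,\dots,t_d^m))=O(m^\delta)$.
\end{lem}
\begin{proof}
The ideal $(t_1^m,\dots,t_d^m)$ does not depend on the choice of linear
coordinates. As $k$ is infinite, we may assume that $t_1,\dots,t_\delta$ is a
system of parameters for $T/(\bg)$. The $t_i^m$ form a regular sequence, so
\eqref{eq:koszul} gives
$$
h(\bg;T/(t_1^m,\dots,t_d^m))=h(\bg,t_1^m,\dots,t_d^m;T)
\le 2^{d-\delta}m^\delta\, h(\bg,t_1,\dots,t_\delta;T).
$$
The last factor is finite and independent of $m$.
\end{proof}

\section{The $p$-group case}\label{sect:pgroup}

In this section $G$ is a non-trivial $p$-group. Put $Z=V^G$ and $d=\dim Z$, and
let $\fp$ be the ideal of $R$ consisting of the invariants that vanish on $Z$.
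The first lemma is well known, see \cite{Fl}.

\begin{lem}\label{lem:transfer}
The zero set of $\ft$ in $V$ is contained in $Z$. Hence some power of $\fp$ is
contained in $\ft$.
\end{lem}
\begin{proof}
If $v\notin Z$, then its stabiliser $H$ is a proper subgroup. Take a polynomial
with value $1$ at $v$ and $0$ on the rest of the orbit $Gv$. The product $b$ of
its $H$-translates lies in $S^H$ and has the same values on $Gv$. So
$\Tr_H^G(b)$ has value $1$ at $v$. The second statement follows from the
Nullstellensatz, since every maximal ideal of $R$ comes from a point of $V$.
\end{proof}

\begin{lem}\label{lem:matrix}
There is a power $q_0$ of $p$ such that the following hold for every $q\ge q_0$
and every finite dimensional graded $D_e^G$-module $M$ killed by $\fT_e$.
\begin{enumerate}
\item[(i)] The dimension of $M$ is divisible by $(q/q_0)^d$.
\item[(ii)] For each list $\bg$ of homogeneous elements of positive degree in
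$R$ there is a constant $\kappa$, independent of $e$ and $M$, such that
$h(\bg;M)\le\kappa\,q^{\delta(\bg)-d}\dim M$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a power $\rho$ of $p$ with $\fp^\rho\subseteq\ft$. Put $q_0=\rho|G|$ and
$m=q/q_0$. Choose linear coordinates $y_1,\dots,y_{n-d},z_1,\dots,z_d$ on $V$
such that $Z$ is given by $y=0$. Then $\gamma z_i-z_i$ is a linear form in the
$y$'s for every $\gamma\in G$. Define invariants
$$
N_i=\prod_{\gamma\in G}\gamma z_i,\qquad t_i=N_i^{\rho}.
$$
They involve only $z_i$ and the $y$'s. Since $t_i$ restricts to $z_i^{q_0}$ on
$Z$, the subring $T=k[t_1,\dots,t_d]$ of $R$ is a polynomial ring.

Let $\lambda$ be an indeterminate, and write the substitution
$z_i\mapsto z_i+\lambda$ as $\tau_i=\sum_l\lambda^l\partial_i^{(l)}$. It is
translation along a vector fixed by $G$, so the Hasse derivatives
$\partial_i^{(l)}$ commute with $G$. For $l<q$ they are $S^q$-linear, and so
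they lie in $D_e^G$. We have
$$
\tau_i(N_i)=\prod_{\gamma\in G}(\gamma z_i+\lambda)
=N_i+\lambda^{|G|}+\sum_{0<l<|G|}c_l\lambda^l
$$
with $c_l\in R$. On $Z$ the product becomes
$(z_i+\lambda)^{|G|}=z_i^{|G|}+\lambda^{|G|}$, so each $c_l$ lies in $\fp$.
Raising to the power $\rho$ gives
\begin{equation}\label{eq:translate}
\tau_i(t_i)\equiv t_i+\lambda^{q_0}\pmod{\ft[\lambda]}.
\end{equation}

Put $\theta_{i,j}=\partial_i^{(jq_0)}$ for $0\le j<m$, so that
$\theta_{i,0}=1$. Among the operators $t_i$ and $\theta_{i,j}$, those with
different $i$ commute. By Lucas' theorem, the Leibniz rule and
\eqref{eq:translate}, we have in $D_e^G/\fT_e$
$$
\theta_{i,j}\theta_{i,j'}=\binom{j+j'}{j}\theta_{i,j+j'},\qquad
\theta_{i,j}\,t_i=t_i\,\theta_{i,j}+\theta_{i,j-1}\quad(j\ge1),
$$
where the first product is zero if $j+j'\ge m$.

Put $T'=k[t_1^m,\dots,t_d^m]$. The algebra presented by these generators and
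relations has $T'$ in its centre, and it is spanned over $T'$ by the $m^{2d}$
monomials $\prod_it_i^{a_i}\theta_{i,j_i}$ with $0\le a_i,j_i<m$. Sending
$\theta_{i,j}$ to the $j$th Hasse derivative with respect to $t_i$ takes these
monomials to the standard $T'$-basis of $\End_{T'}(T)$. So the algebra is
$\End_{T'}(T)$, a matrix algebra over $T'$. By Morita equivalence
$M\cong T\otimes_{T'}M'$ for some $T'$-module $M'$. The $t_i$ act nilpotently
on $M$, because $M$ is graded and finite dimensional. Thus $M$ has a filtration
by $T$-submodules with $m^{-d}\dim M$ sections, each isomorphic to
$T/(t_1^m,\dots,t_d^m)$. This proves (i).

Let $g\in R$ be homogeneous of positive degree. The polynomial $(g|_Z)^{|G|}$
is a polynomial in the $z_i^{|G|}$, so $g^{|G|}$ is congruent modulo $\fp$ to a
polynomial in the $N_i$. Hence $g^{q_0}$ is congruent modulo $\ft$ to the
homogeneous element $\tilde g\in T$ defined by
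$\tilde g(z_1^{q_0},\dots,z_d^{q_0})=(g|_Z)^{q_0}$. For a list $\bg$, the
dimension of $T/(\tilde\bg)$ is that of the zero set of $\bg$ in $Z$, so it is
at most $\delta(\bg)$. By \eqref{eq:power} and the filtration of $M$,
$$
h(\bg;M)\le h(\bg^{q_0};M)=h(\tilde\bg;M)
\le m^{-d}\dim M\cdot h(\tilde\bg;T/(t_1^m,\dots,t_d^m)).
$$
Now (ii) follows from lemma \ref{lem:trunc}.
\end{proof}

\section{Applying to invariant rings I}\label{sect:I}

Let $G$ again be any finite subgroup of $\GL(V)$. Call a sequence
$(M_e)_{e\ge0}$ of $R$-modules of finite length \emph{moderate} if
$$
h(\bg;M_e)=O(q^{\delta(\bg)})
$$
for every list $\bg$ of homogeneous elements of positive degree in $R$. We
prove the following two statements together, by induction on $|G|$.
\begin{enumerate}
\item[(A)] The ranks of the indecomposable summands of the $X_e$ in $\cC_G$ are
bounded.
\item[(B)] The sequence of $R$-modules $\Phi^G(X_e)$ is moderate.
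\end{enumerate}
If $G$ is trivial, then every summand has rank one, and $\Phi^G(X_e)$ is the
quotient of $S$ by the $q$th powers of the variables. So (B) is lemma
\ref{lem:trunc}. From now on we assume that $G$ is non-trivial and that (A) and
(B) hold for its proper subgroups.

We first construct the resolution. Let $\Omega$ be the disjoint union of the
$G$-sets $G/H$, with $H$ proper. Put $B_j=k[\Omega^j]$ for $j\ge0$, so that
$B_0=k$, and define
$$
d_B(\omega_1,\dots,\omega_j)
=\sum_{i=1}^j(-1)^{i-1}(\omega_1,\dots,\widehat{\omega_i},\dots,\omega_j).
$$
Each proper subgroup $H$ fixes a point of $\Omega$. Inserting this point in the
first position gives an $H$-linear map $\sigma_H$ with
$d_B\sigma_H+\sigma_Hd_B=1$. We obtain an exact complex in $\cC_G$
$$
\cdots\to X_e\otimes B_2\to X_e\otimes B_1\to X_e\to0 .
$$
Let $C^e=\Phi^G(X_e\otimes B)$. This is a complex of finite dimensional graded
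$D_e^G$-modules, where $D_e^G$ acts through the first tensor factor, and
$C^e_0=\Phi^G(X_e)$. It need not be exact.

Fix $j\ge1$. Every point of $\Omega^j$ has a proper stabiliser. So
$X_e\otimes B_j$ is a direct sum of modules $\Ind_H^GX_e$ with $H$ proper,
indexed by a finite set that does not depend on $e$. By (A) for these
subgroups, its indecomposable summands have rank at most some $r'$ independent
of $e$. By lemma \ref{lem:ind},
$$
h\bigl(\bg;\Phi^G(\Ind_H^GX_e)\bigr)\le r_H|G|\,h\bigl(\bg;\Phi^H(X_e)\bigr),
$$
where $r_H$ is the bound in (A) for $H$. Since $R\subseteq S^H$, statement (B)
for $H$ now shows that
\begin{equation}\label{eq:terms}
\text{the sequence $(C^e_j)_{e\ge0}$ is moderate for each $j\ge1$.}
\end{equation}

Next we look at the action of transfers. If $H$ is proper and $u\in D_e^H$,
then $\Tr_H^G(u\otimes\sigma_H)$ is a homotopy in $\cC_G$ between
$\Tr_H^G(u)\otimes1$ and zero. Applying $\Phi^G$, we see that
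\begin{equation}\label{eq:killed}
\fT_e\,H_j(C^e)=0\qquad\text{for all $j\ge0$.}
\end{equation}
If $u\in S^H$, then this homotopy is $S^{1/q}$-linear, so the induced homotopy
on $C^e$ is $R$-linear.

We also need to interpret the two lowest homology groups. Consider the complex
$X_e\otimes B_2\to X_e\otimes B_1\to X_e$, and decompose its terms into
indecomposables. If $\Phi^G$ does not kill a differential, then some matrix
entry of that differential is invertible. Row and column operations then split
off a complex $Y\xrightarrow{\ \sim\ }Y$. After finitely many such steps we are
left with a direct summand $U_2\to U_1\to U_0$ whose differentials are killed
by $\Phi^G$. The map $U_1\to U_0$ is onto, and
\begin{equation}\label{eq:minimal}
X_e\cong U_0\oplus X',\qquad H_0(C^e)\cong\Phi^G(U_0),\qquad
H_1(C^e)\cong\Phi^G(U_1),
\end{equation}
where $X'$ and $U_1$ are direct summands of $X_e\otimes B_1$. The last two
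isomorphisms respect the decomposition $\Phi^G=\bigoplus_Y\Phi_Y$.

Suppose that $G$ is not a $p$-group. The transfer from a Sylow $p$-subgroup
shows that $1\in\fT_e$. So $C^e$ is exact by \eqref{eq:killed}, and $U_0=0$.
This gives (A), and (B) follows from lemma \ref{lem:bottom} and
\eqref{eq:terms}.

Now suppose that $G$ is a $p$-group. Let $d$ and $q_0$ be as in section
\ref{sect:pgroup}. We may ignore the finitely many $e$ with $q<q_0$. Choose
generators $\bff=(f_1,\dots,f_c)$ of $\ft$, each of which is the transfer of a
homogeneous element from a proper subgroup. We may take them of positive
degree, since the transfer of a constant is zero. By lemma \ref{lem:transfer}
we have $\delta(\bff)\le d$. Each $f_i$ is null-homotopic on $C^e$ by an
$R$-linear homotopy, so corollary \ref{cor:bound} and \eqref{eq:terms} give
\begin{equation}\label{eq:small}
\dim H_j(C^e)\le\sum_{i=j}^{j+c}h(\bff;C^e_i)=O(q^d)
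\qquad\text{for each $j\ge1$.}
\end{equation}
Taking $j=1$ and using \eqref{eq:minimal}, we get
\begin{equation}\label{eq:rank}
\dim H_0(C^e)\le\rank U_0\le\rank U_1\le r'\dim H_1(C^e)=O(q^d).
\end{equation}

Let $Y$ be an indecomposable summand of $U_0$. The $Y$-component of $H_0(C^e)$
is a non-zero graded $D_e^G$-module killed by $\fT_e$. By lemma
\ref{lem:matrix}(i), at least $(q/q_0)^d$ summands of $U_0$ are similar to $Y$.
Therefore
$$
\rank Y\le(q_0/q)^d\rank U_0,
$$
and this is bounded by \eqref{eq:rank}. The indecomposable summands of $X'$
have rank at most $r'$, so (A) holds.

By \eqref{eq:small} and \eqref{eq:rank} we have $\dim H_j(C^e)=O(q^d)$ for each
$j\ge0$. Together with \eqref{eq:killed} and lemma \ref{lem:matrix}(ii), this
shows that each sequence $(H_j(C^e))_{e\ge0}$ is moderate. Lemma
\ref{lem:bottom} and \eqref{eq:terms} then give (B), and the induction is
complete.

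Finally, apply (B) to a homogeneous system of parameters $\bg$ of $R$. We get
$h(\bg;\Phi^G(X_e))=O(1)$. Each non-zero $\Phi_Y(X_e)$ contributes at least $1$
to this number, by the graded Nakayama lemma. We have proved the following.

\begin{thm}\label{thm:bounded}
Let $k$ be algebraically closed of characteristic $p$, and let $G$ be a finite
subgroup of $\GL(V)$. There are integers $r$ and $s$ such that, for every $q$,
the indecomposable summands of $S^{1/q}$ in $\cC_G$ have rank at most $r$ and
fall into at most $s$ similarity classes.
\end{thm}

\begin{cor}\label{cor:bounded}
For every $q$, the indecomposable graded summands of the $R$-module $R^{1/q}$
have rank at most $r$ and fall into at most $rs$ similarity classes.
\end{cor}
\begin{proof}
Take invariants in a decomposition of $S^{1/q}$. By Galois descent, $Y^G$ is a
torsion-free $R$-module of rank $\rank_SY$.
\end{proof}

\section{Applying to invariant rings part II}\label{sect:II}

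We now suppose that the representation is defined over a finite field
$\F\subset k$, so that $G\le\GL_n(\F)$ in a suitable basis. Let $S_\F$ be the
polynomial ring over $\F$. As $\F$ and $k$ are perfect, we have
$S_\F^{1/q}\otimes_\F k=S^{1/q}$.

Let $Y$ be an indecomposable graded $G$-equivariant summand of $S_\F^{1/q}$.
The degrees of its generators lie in $[0,n)$. They also lie in a single coset
of $\Z$, since sorting degrees by cosets splits any graded module. The ring
$\End(Y)_0$ is finite and local, so its residue ring is a finite field $\F'$.
The algebra $\F'\otimes_\F k$ is a product of copies of $k$, and so
$Y\otimes_\F k$ is a direct sum of pairwise non-isomorphic indecomposable
objects. There are only $n$ possibilities for their lowest degrees, so at most
$n$ of them lie in any one similarity class. Theorem \ref{thm:bounded} gives
$$
\rank Y\le nrs .
$$

After a shift, $Y$ is therefore free on at most $nrs$ generators with degrees
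in $\{0,\dots,n-1\}$. There are finitely many such graded free modules. An
action of $G$ on one of them is determined by the images of the generators, and
these lie in homogeneous components, which are finite sets. So there are
finitely many possibilities for $Y$ up to similarity. Extending scalars and
taking invariants, we obtain the main theorem.

\begin{thm}\label{thm:ffrt}
Let $k$ be a perfect field of characteristic $p$, and let $G$ be a finite
subgroup of $\GL(V)$ such that the representation $V$ is defined over a finite
subfield of $k$. Then the modules $S^{1/q}$, for all $q$ together, have only
finitely many indecomposable graded $G$-equivariant summands up to similarity.
In particular $S^G$ has FFRT.
\end{thm}

The hypothesis holds automatically if $k$ is finite or $k=\overline{\F}_p$. So
this answers the question of Hashimoto and Singh. The argument they use for
their counterexample \cite[theorem 3.1]{HS}, combined with Lang's theorem,
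gives a converse.

\begin{cor}\label{cor:iff}
Let $k$ be algebraically closed, and suppose that $G$ contains no
pseudo-reflections. Then $S^G$ has FFRT if and only if $V$ is defined over a
finite field.
\end{cor}
\begin{proof}
Suppose that $R=S^G$ has FFRT. As $G$ has no pseudo-reflections, taking
invariants is an equivalence from graded $G$-equivariant reflexive $S$-modules
to graded reflexive $R$-modules \cite[lemma 2.2]{HS}. So all the $X_e$ are
direct sums of shifts of finitely many objects $Y_1,\dots,Y_l$.

For $e\ge1$, the part of $X_e$ in degrees $1/q+\Z$ is a direct summand. Its
lowest homogeneous component is the inverse Frobenius twist $(V^*)^{1/q}$. This
$n$-dimensional $kG$-module is therefore a direct sum of lowest components of
the $Y_i$, which leaves finitely many possibilities for its isomorphism class.
So two of the twists are isomorphic.

It follows that there are $a\in\GL_n(k)$ and a non-trivial power $F$ of the
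Frobenius map of $\GL_n(k)$ such that $F(\gamma)=a\gamma a^{-1}$ for all
$\gamma\in G$. By Lang's theorem \cite{L} we can write $a=F(b)^{-1}b$. Then $F$
fixes every element of $bGb^{-1}$, so this group has entries in a finite field.
The other implication is theorem \ref{thm:ffrt}.
\end{proof}

\begin{cor}\label{cor:KS}
Let $k$ be finite, and let $S_+^{[q]}$ be the ideal generated by the $q$th
powers of the variables. Then the $kG$-modules $S/S_+^{[q]}$, for all $q$
together, have only finitely many indecomposable summands up to isomorphism.
\end{cor}
\begin{proof}
The module $S/S_+^{[q]}$ is the twist of $S^{1/q}/S_+S^{1/q}$ by one of the
finitely many automorphisms of $k$. Apply theorem \ref{thm:ffrt}.
\end{proof}

Each homogeneous component of $S$ is a component of $S/S_+^{[q]}$ for large
$q$. So corollary \ref{cor:KS} contains the finiteness assertion of \cite{KS}.

\section{Applying to invariant rings part III}\label{sect:III}

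We return to an arbitrary algebraically closed field $k$ and consider local
cohomology. Let $I$ be an ideal of $R$, not necessarily homogeneous, generated
by a list $\bx$. We write $H^i(\bx;-)$ for Koszul cohomology. The proofs for
rings with FFRT in \cite{HNB,DQ} rest on the fact that only finitely many
modules occur in the $R^{1/q}$. Here infinitely many may occur, but they lie in
a family of finite type.

\begin{lem}\label{lem:family}
Fix $\bx$, $i$ and $r$. The number of associated primes of $H^i(\bx;Y^G)$ is
bounded as $Y$ runs through the objects of $\cC_G$ of rank at most $r$ that are
generated in degrees $0,\dots,n-1$.
\end{lem}
\begin{proof}
We may fix the underlying graded free $S$-module $L$. The compatible actions of
$G$ on $L$ are given by finitely many coefficients, subject to polynomial
equations. So they are the fibres, at closed points, of an action on
$L\otimes\cO$ for some finitely generated $k$-algebra $\cO$. By noetherian
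induction on $\Spec\cO$ it suffices to treat a family over a domain $\cO$, and
we are free to invert finitely many non-zero elements of $\cO$. By generic
freeness we may then assume that any given finite collection of finitely
generated modules over finitely generated $\cO$-algebras is free over $\cO$.

The invariants of $L\otimes\cO$ are the kernel of the map
$v\mapsto(\gamma v-v)_{\gamma\in G}$ between finitely generated
$R\otimes\cO$-modules. We make all the kernels, images and cokernels involved
free over $\cO$, along with the Koszul cohomology. Then taking invariants, and
then Koszul cohomology, commutes with reduction modulo each maximal ideal $\fn$
of $\cO$. So it is enough to bound the number of associated primes of
$M/\fn M$, for a fixed finitely generated $R\otimes\cO$-module $M$.

Taking a prime filtration of $M$ and using generic freeness again, we reduce to
the case where $M$ is a quotient domain $E$ of $R\otimes\cO$ that contains
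$\cO$. After a further localisation of $\cO$, Noether normalisation makes $E$
finite over a polynomial subring $\cO[u]=\cO[u_1,\dots,u_l]$. Being
torsion-free, $E$ embeds in some $\cO[u]^N$, and we may assume that the
cokernel is free over $\cO$. Then $E/\fn E$ embeds in $k[u]^N$. Its associated
primes therefore meet $k[u]$ in zero. So they correspond to primes of the
algebra $(E/\fn E)\otimes_{k[u]}k(u)$. This algebra has dimension at most $N$
over $k(u)$, and so has at most $N$ primes.
\end{proof}

As in section \ref{sect:II}, every indecomposable summand of $X_e$ is similar
to one generated in degrees $0,\dots,n-1$. By theorem \ref{thm:bounded} and
lemma \ref{lem:family}, there is a number $\nu$ independent of $q$ such that
$H^i(\bx;R^{1/q})$ has at most $\nu$ associated primes. This module is the
restriction of scalars of $H^i(\bx^q;R)$ along the $e$th Frobenius map, and so
the two modules have the same associated primes.

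Now $H^i_I(R)=\varinjlim_qH^i(\bx^q;R)$. Let $P$ be an associated prime of the
limit, say the annihilator of $\xi$. As $P$ is finitely generated, it kills a
representative of $\xi$ in $H^i(\bx^q;R)$ for all large $q$, and it is then
exactly the annihilator of that representative. Thus any finite set of
associated primes of $H^i_I(R)$ consists of associated primes of a single
$H^i(\bx^q;R)$. Hence $H^i_I(R)$ has at most $\nu$ associated primes.

If $k$ is not algebraically closed, then invariants and local cohomology both
commute with the faithfully flat extension to $\overline{k}$. Every associated
prime of $H^i_I(R)$ is the contraction of an associated prime of
$H^i_I(R)\otimes_k\overline{k}$. So we have the following.

\begin{thm}\label{thm:ass}
Let $k$ be any field of characteristic $p$, let $G$ be a finite subgroup of
$\GL(V)$, and put $R=k[V]^G$. For every ideal $I$ of $R$ and every $i$, the
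module $H^i_I(R)$ has finitely many associated primes. In particular its
support is closed.
\end{thm}

\section{The case of a finite extension of a torus}

A linearly reductive algebraic group in characteristic $p$ has a torus as its
identity component, and its component group has order prime to $p$. For
representations defined over a finite field, the second condition can be
dropped from the theorem of Smith and Van den Bergh. We use their result that
FFRT passes to graded direct summands \cite[proposition 3.1.6]{SV}, and recall
the argument in the case we need.

\begin{thm}
Let $k$ be algebraically closed, and let $\Gamma$ be a closed subgroup of
$\GL_n(k)$ that is defined over a finite field. If the identity component
$\Gamma^\circ$ is a torus, then $S^\Gamma$ has FFRT.
\end{thm}
\begin{proof}
For a large enough finite field $\F$, the finite group $G=\Gamma(\F)$ meets
every component of $\Gamma$. The projection of $S$ onto its weight zero part
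$S^{\Gamma^\circ}$ is $S^{\Gamma^\circ}$-linear and commutes with $G$. So
$A=S^\Gamma$ is a graded direct summand of $R=S^G$ as an $A$-module. Hence
$A^{1/q}$ is a direct summand of $R^{1/q}$.

Let $M_1,\dots,M_l$ be the Frobenius summands of $R$, which are finite in
number by theorem \ref{thm:ffrt}, shifted to start in degree zero. Let $b$ be
the sum of the degrees of a finite set of homogeneous algebra generators of
$A$. Then $A^{1/q}$ is generated over $A$ in degrees at most $b$. An
indecomposable summand of it has a local ring of degree zero endomorphisms. So
it is similar to an $A$-module summand of some $M_j$ that is generated in
degrees at most $b$. Pairwise non-isomorphic summands of this kind split off
from $M_j$ simultaneously. Their number is therefore at most the dimension of
the part of $M_j$ in degrees at most $b$, which is finite.
\end{proof}

\end{document}
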